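\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\pc}{\preccurlyeq}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Non-Linear Additive Twists in the Full Sublinear Range]{Non-Linear Additive Twists of $\mathrm{GL}_3$ Hecke Eigenvalues in the Full Sublinear Range}
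\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove power-saving cancellation between the Hecke eigenvalues of any cuspidal automorphic representation of $\GL_3$ over $\mathbb{Q}$ and $e(\alpha n^\beta)$, for every $0<\beta<1$. Earlier methods require $\beta<\frac56$. The key step is van der Corput differencing for families of unitary operators, which gains a power over the double large sieve. A second argument, based on a Poincar\'e series and a count of integral flags, gives the explicit exponent $\frac12+\frac{3\beta}5$, and the exponent $\frac{37}{42}$ at $\beta=\frac23$. These results improve the theorem of Kaneko--Leung (2023).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of Main Results}
Let $\mathfrak F_3$ be the set of cuspidal automorphic representations of $\GL_3(\mathbb A_{\mathbb Q})$ whose central character is unitary and trivial on the positive reals. For $\pi\in\mathfrak F_3$, write $L(s,\pi)=\sum_n\lambda_\pi(n)n^{-s}$ and
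\[
\mathcal A_\pi(T,\alpha,\beta)\coloneqq\sum_{n\le T}\lambda_\pi(n)e(\alpha n^\beta).
\]
Rankin--Selberg theory bounds this sum by $O(T)$, and the basic problem is to save a power of $T$. Miller~\cite{Mil} obtains the exponent $\frac34$ when $\beta=1$.

Several exponents are known for $\beta<1$, some of them for smoothed sums and at level one. Ren--Ye~\cite{RY} obtain $\frac{3\beta}2$, and Kumar--Mallesham--Singh~\cite{KMS} obtain $\frac34+\frac{9\beta}{28}$. Using the iteration of Aggarwal--Leung--Munshi~\cite{ALM}, Kaneko--Leung~\cite[Theorem~1.1]{KL} show that
\begin{equation}\label{KL}
\mathcal A_\pi(T,\alpha,\beta)\ll T^{\frac23+\frac{5\beta}{12}+\epsilon}+T^{\frac78+\epsilon}+T^{\frac{19}{14}-\beta+\epsilon}\qquad(\tfrac5{14}<\beta<\tfrac45).
\end{equation}
The second moment bound of Dasgupta--Leung--Young~\cite{DLY} gives $\frac12+\frac{2\beta}3$ by Mellin inversion. The widest range known to us comes from Munshi's method~\cite{Mun}, as refined by Aggarwal~\cite{Agg} and Huang~\cite{Hua}. Its exponent $\frac34+\frac{3\beta}{10}$ is nontrivial for $\beta<\frac56$. For comparison, Mellin inversion and the Lindel\"of hypothesis give $\frac12+\frac\beta2$, which is nontrivial exactly when $\beta<1$. We reach this whole range unconditionally.

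\begin{theorem}\label{main}
Let $\pi\in\mathfrak F_3$, $\alpha\ne0$ and $0<\beta<1$. There exists $\delta=\delta(\beta)>0$ such that
\[
\mathcal A_\pi(T,\alpha,\beta)\ll_{\pi,\alpha,\beta}T^{1-\delta}.
\]
\end{theorem}

Below $\frac56$ we also improve the exponent.

\begin{theorem}\label{explicit}
Let $\pi\in\mathfrak F_3$, $\alpha\ne0$ and $0<\beta<1$. For any $\epsilon>0$,
\[
\mathcal A_\pi(T,\alpha,\beta)\ll_{\pi,\alpha,\beta,\epsilon}T^{\frac12+\frac{3\beta}5+\epsilon}+T^{\frac35+\epsilon},\qquad
\mathcal A_\pi(T,\alpha,\tfrac23)\ll_{\pi,\alpha,\epsilon}T^{\frac{37}{42}+\epsilon}.
\]
\end{theorem}

The first bound is stronger than~\eqref{KL} wherever the latter applies, and stronger than all the unconditional bounds above for $\frac59<\beta<\frac56$. For $\beta\le\frac59$ it follows from the method of Ren--Ye. The second bound replaces the exponent $\frac{17}{18}$ of~\cite[Corollary~1.2]{KL}. The saving in Theorem~\ref{main} is effective but extremely small near $\beta=1$. We obtain nothing for $\beta>1$, and square-root cancellation remains far away.

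Theorem~\ref{main} rests on a smoothed estimate that is uniform in the size of the phase. Put
\begin{equation}\label{defS}
\mathcal S\coloneqq\sum_n\lambda_\pi(n)e(-\varphi(n))V\Big(\frac nN\Big),\qquad\varphi'(x)=\frac PN\Big(\frac xN\Big)^{\beta-1},
\end{equation}
where $\varphi$ is real, $P>0$, and $V$ is real, smooth and supported in $[1,2]$.

\begin{theorem}\label{smooth}
Let $\pi\in\mathfrak F_3$, $0\le\beta<1$ and $\eta>0$. There exists $\delta=\delta(\beta,\eta)>0$ such that $\mathcal S\ll N^{1-\delta/2}$ whenever $N^{3/4}\le P\le N^{1-\eta}$ and $V^{(j)}\ll_jN^{\delta j}$ for all $j\ge0$.
\end{theorem}

\subsection{Heuristic Sketch}
The following outline is informal and is not used in the proofs.

\subsubsection{Reduction to a Bilinear Form}
As in Jutila's method~\cite{Jut}, we approximate $\varphi'$ by fractions $a/q$, taking $q$ slightly larger than $N^{1/3}$. We then apply Vorono\u{\i}, Cauchy--Schwarz and Poisson, as in~\cite{Mun}. For each pair of denominators, this leaves a bilinear form in numerators of size $A\approx PN^{-2/3}$, with a phase of size $Y\approx N^{1/3}$. Estimating it termwise succeeds when $A<Y^{1/2}$, that is, when $\beta<\frac56$. The double large sieve~\cite{BI} only recovers the trivial bound for $\mathcal S$.

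\subsubsection{Differencing Unitary Operators}
The form is an inner product $\langle v_1,v_2\rangle$ in $L^2(\R)$. Because the numerators are integers, each $v_i$ is nearly fixed by a unitary operator $U_i$, which quantises a Hamiltonian flow for time $A/Y$. The condition $\beta<1$ says that this time is short. It suffices to find cancellation in $\sum_jU_1^{-j}U_2^lU_1^j$. We use van der Corput's inequality in Hilbert space, a device familiar from ergodic theory~\cite{Ber}. Each differencing step replaces the family by one that varies more slowly, and after a bounded number of steps the sum can be evaluated like a geometric series.

\subsubsection{A Poincar\'e Series}
For Theorem~\ref{explicit}, we write $\mathcal S$ as the inner product of a Poincar\'e series (compare~\cite{BFG}) with a vector in $\pi$ whose norm has been reduced by unipotent averaging. The averaging is Venkatesh's idea~\cite{Ven}, and the shape of the vector follows the microlocal viewpoint of~\cite{NV,Nel}. We sum the series over a Heisenberg group first, and bound the rest by counting flags in $\Z^3$. This gives $|\mathcal S|^2\ll N(R^6+P^2R^{-4})$ for a parameter $R$. When $\beta=\frac23$, the phase has an extra symmetry, and $R^6$ can be replaced by $R^5+P^{1/2}R^3$.

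\section{Conventions}
We write $e(x)=e^{2\pi ix}$ and $\widehat w(\xi)=\int w(x)e(-x\xi)\,dx$, and $\E$ denotes an average. Implied constants may depend on $\pi,\alpha,\beta,\eta,\epsilon$ and on orders of derivatives. A quantity is \emph{negligible} if it is smaller than any fixed negative power of the main parameter. Infinite tails that we discard in this way also decay rapidly in the summation variable.

When an auxiliary parameter $L\ge2$ is present, $X\pc X'$ means $X\ll L^CX'$. Here $C$ depends only on the fixed data and on the order of the derivative or expansion in question. We write $X\approx X'$ if $X\pc X'\pc X$, and $\mathcal O(X)$ for a number or operator of norm $\pc X$.

For $X\ge1$, an \emph{$X$-bump} is a real smooth function $V$, supported in a subinterval of $[1,2]$ of length $O(1/X)$, with $V^{(j)}\ll X^j$. Its total variation is $O(1)$.

\section{Applications}

\subsection{Short Dirichlet Polynomials}
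The method of~\cite{Mun,Agg} finds cancellation in $\sum_{n\asymp N}\lambda_\pi(n)n^{-it}$ when $N>t^{6/5+\epsilon}$. Take $\beta=0$ and $P=t/2\pi$ in Theorem~\ref{smooth}, and remove the weight by Cauchy--Schwarz. This covers the shorter lengths down to $t^{1+\eta}$.

\begin{corollary}
Let $\pi\in\mathfrak F_3$ and $\eta>0$. There exists $\delta>0$ such that
\[
\sum_{N<n\le2N}\lambda_\pi(n)n^{-it}\ll N^{1-\delta}\qquad(t\ge1,\ t^{1+\eta}\le N\le t^{5/4}).
\]
\end{corollary}

\subsection{Hardy's Function}
Let $Z(t,\pi)$ be Hardy's function for $L(s,\pi)$. By~\cite[Theorem~3.2]{KL}, the bound $\mathcal A_\pi(T,\alpha,\frac23)\ll_\alpha T^{1-\eta+\epsilon}$ implies $\int_0^TZ(t,\pi)\,dt\ll T^{5/4-3\eta/2+\epsilon}$. Theorem~\ref{explicit} allows $\eta=\frac5{42}$, which lowers the exponent $\frac76$ obtained there to $\frac{15}{14}$.

\section{Analytic Preliminaries}

\subsection{Oscillatory Integrals}
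We freely use integration by parts, and the first and second derivative tests with weights of bounded variation. The next lemma follows from~\cite[Theorem~7.7.5]{Hor}.

\begin{lemma}\label{stat}
Let $\Phi(\nu,x)$ be a fixed real smooth function near a compact rectangle. Suppose that $\partial_\nu^2\Phi\ne0$, and that $\partial_\nu\Phi$ vanishes at $\nu=\nu_x$. Let $w$ be supported in the rectangle and satisfy $\partial^{\mathbf j}w\ll X^{|\mathbf j|}$, where $1\le X\ll P^{2/5}$. Then, for any $C$,
\[
\int w(\nu,x)e(P\Phi(\nu,x))\,d\nu=P^{-1/2}e(P\Phi(\nu_x,x))\Omega(x)+O(P^{-C}).
\]
Here $\Omega^{(j)}\ll X^j$, and $\Omega(x)=0$ unless $(\nu_x,x)\in\operatorname{supp}w$.
\end{lemma}

\subsection{Symbol Calculus}\label{calculus}
Given $Y\ge2$, put $D=(2\pi iY)^{-1}d/du$ on $L^2(\R)$, and
\[
\Op(p)v(u)=\int p(u,\tau/Y)\widehat v(\tau)e(u\tau)\,d\tau .
\]
Let $\mathcal C$ be the class of operators $\Op(p)$ for which all derivatives of $p$ are $\pc1$. We say that $B$ has \emph{principal symbol} $p$ if $B\in\Op(p)+Y^{-1}\mathcal C$. We need the following standard facts~\cite[Chapter~4]{Zwo}.
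\begin{itemize}
\item Every $B\in\mathcal C$ has $\|B\|\pc1$.
\item If $B,B'\in\mathcal C$ have principal symbols $p,p'$, then $BB'$ and $2\pi iY[B,B']$ lie in $\mathcal C$. Their principal symbols are $pp'$ and $\partial_\xi p\,\partial_up'-\partial_up\,\partial_\xi p'$.
\end{itemize}
In these statements each bound involves only finitely many derivatives of the symbols, so the losses are indeed powers of $L$.

Let $G,\Theta$ be real smooth functions with support and derivatives $\pc1$. The operator $G(D+\Theta')=e(-Y\Theta)G(D)e(Y\Theta)$ has symbol
\[
\int\widehat G(s)\,e\big(s\xi+Y\Theta(u+s/Y)-Y\Theta(u)\big)\,ds.
\]
It therefore lies in $\mathcal C$ and has principal symbol $G(\xi+\Theta'(u))$.

\section{Automorphic Preliminaries}

\subsection{Hecke Eigenvalues}
Let $\q$ be the conductor of $\pi$. Rankin--Selberg theory gives
\begin{equation}\label{RS}
\sum_{n\le x}|\lambda_\pi(n)|^2\ll x,\qquad\sum_{\substack{m_0^2m\le x\\(m_0,\q)=1}}|\lambda_{\widetilde\pi}(m_0,m)|^2\ll x^{1+\epsilon}.
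\end{equation}
Moreover $|\lambda_\pi(n)|^2\le\lambda_{\pi\times\widetilde\pi}(n)$ by~\cite[Lemma~3.1]{JLW}, and Landau's theorem~\cite{CN} gives $\sum_{n\le x}\lambda_{\pi\times\widetilde\pi}(n)=cx+O(x^{4/5+\epsilon})$. Hence
\begin{equation}\label{short}
\sum_{T-T/X<n\le T}|\lambda_\pi(n)|\ll TX^{-1}+T^{\frac9{10}+\epsilon}X^{-\frac12}\qquad(1\le X\le T).
\end{equation}

\subsection{Vorono\u{\i} Summation}
The following formula is due to Miller--Schmid~\cite{MS} at level one. For ramified $\pi$, see Ichino--Templier~\cite{IT} and, in this classical form, Zhou~\cite{Zho}. The expansion of the kernel is in~\cite[Lemmas~6 and~7]{Blo} for Maa{\ss} forms, and in~\cite{Qi} in general.

\begin{lemma}\label{voronoi}
Let $(a\q,q)=1$ and $h\in C_c^\infty(0,\infty)$. Then
\[
\sum_n\lambda_\pi(n)e\Big(\frac{an}q\Big)h(n)=\frac{\omega_q}{q^2}\sum_\pm\sum_{m_0\mid q}\sum_{m\ge1}m_0\lambda_{\widetilde\pi}(m_0,m)S\Big(\overline{a\q},\pm m;\frac q{m_0}\Big)\int h(y)J_\pm\Big(\frac{m_0^2my}{\q q^3}\Big)dy,
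\]
where $|\omega_q|=1$ and $J_\pm$ depends only on $\pi$. Each $J_\pm(x)$ is a sum over $\varsigma=\pm1$ of terms
\[
x^{-1/3}e(3\varsigma x^{1/3})\big(c+E(x)\big),
\]
with $c$ constant and $x^jE^{(j)}(x)\ll x^{-1/3}$ for all $x>0$ and $j\ge0$.
\end{lemma}

\subsection{Whittaker Functions}\label{whittaker}
Let $G=\SL_3(\R)$. Let $\Gamma\subset\SL_3(\Z)$ consist of the matrices whose last row is $(0,0,1)$ modulo $\q$. Let $U$ be the upper unipotent group, and put $\psi(u)=e(u_{12}+u_{23})$ and $\ba(n)=n^{-1/3}\diag(n,1,1)$. A smooth vector of $\pi$ that is new at every finite place restricts to a bounded function $\phi$ on $\Gamma\backslash G$. By~\cite{JPSS,Mat},
\begin{equation}\label{fourier}
\int_{U(\Z)\backslash U}\phi(ug)e(-nu_{12}-u_{23})\,du=\frac{\lambda_\pi(n)}nW_\phi(\ba(n)g)\qquad(n\ge1),
\end{equation}
where $W_\phi$ is defined by the case $n=1$. We fix such a vector $\phi_0$ with $W_{\phi_0}(1)=1$.

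\section{Proof of Theorem~\ref{main}}

\subsection{Smoothing}
Replacing $\pi$ by $\widetilde\pi$ if necessary, we may assume that $\alpha<0$. Partition $[1,T]$ smoothly and dyadically according to the distance from $0$ and from $T$, stopping at distance $T/X$ from $T$. By~\eqref{short},
\begin{equation}\label{smoothing}
\mathcal A_\pi(T,\alpha,\beta)\ll T^\epsilon\big(\sup|\mathcal S|+TX^{-1}+T^{\frac9{10}}X^{-\frac12}\big).
\end{equation}
Here $P=|\alpha|\beta N^\beta$. The supremum is over $N\le T$ and over $X'$-bumps $V$ with $X'\le X$, where $X'=1$ unless $N\asymp T$. For $\beta>\frac34$, Theorem~\ref{main} follows from~\eqref{smoothing} and Theorem~\ref{smooth} with $\eta=\frac{1-\beta}2$ and $X=T^\delta$. For $\beta\le\frac34$, it follows from Theorem~\ref{explicit}.

We now prove Theorem~\ref{smooth}. Let $L=N^\delta$ and $K=L^{C_0}$. We shall choose $C_0$ large and then $\delta$ small, and the exponents implicit in $\pc$ will depend on neither. Put
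\[
Q=(KN)^{1/3},\qquad Y=\frac N{Q^2},\qquad M=\frac NK,\qquad A=\frac{QP}N,\qquad\Delta=LQ^2.
\]
Then $N^{1/4}\le Y\le N^{1/3}$, $MN=Q^3Y^3$ and $A\le KN^{-\eta}Y$.

\subsection{Farey Dissection}
Fix a real $\omega\in C_c^\infty(-1,1)$ with $\int\omega^2=1$. By Parseval's identity,
\[
\mathcal S=\frac1\Delta\int_\R\int_{-1/2}^{1/2}\Lambda(x,\theta)\,\Xi(x,\theta)\,d\theta\,dx,
\]
where
\[
\Lambda=\sum_n\lambda_\pi(n)\omega\Big(\frac{n-x}\Delta\Big)e(-n\theta),\qquad
\Xi=\sum_nV\Big(\frac nN\Big)\omega\Big(\frac{n-x}\Delta\Big)e(n\theta-\varphi(n)).
\]
Define $x_\theta$ by $\varphi'(x_\theta)=\theta$. Note that $\Delta^2P/N^2\ge P/Y^2\ge N^{1/12}$. Poisson summation and integration by parts therefore show that $\Xi$ is negligible unless $\theta\asymp P/N$ and $x=x_\theta+O(\Delta)$. The second derivative test gives $\Xi\ll NP^{-1/2}$.

By Dirichlet's theorem, there is a reduced fraction with $|\theta-a_0/q_0|\le1/(q_0Q)$ and $q_0\le Q$. Since $a_0/q_0\asymp P/N$, the $\theta$ with $q_0\le Q/L$ have measure $O(P/(NL))$. By Cauchy--Schwarz and~\eqref{RS}, they contribute
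\begin{equation}\label{exceptional}
\ll\frac1\Delta(\Delta N)^{1/2}\Big(\frac P{NL}\cdot\Delta\cdot\frac{N^2}P\Big)^{1/2}=NL^{-1/2}.
\end{equation}

Suppose that $q_0>Q/L$. Take the Farey neighbour $a'/q'$ of $a_0/q_0$, with $q'\le q_0$, on the side away from $\theta$. There is an integer $1\le l\le\q$ for which $q=q'+lq_0$ is coprime to $\q$. With $a=a'+la_0$, we have
\[
(a\q,q)=1,\qquad q\approx Q,\qquad a\approx A,\qquad Q^{-2}\ll|\theta-a/q|\ll L^2Q^{-2}.
\]
Also $x_\theta-x_{a/q}\pc N^2/(PQ^2)\le Q^2$. The remaining part of $\mathcal S$ is thus
\begin{equation}\label{farey}
\pc\frac N{P^{1/2}Q^2}\sum_q\sum_a\sup|\Lambda(x,\theta)|,
\end{equation}
where the supremum is over $\theta$ as above and $x-x_{a/q}\pc Q^2$.

\subsection{Vorono\u{\i} Summation}
Apply Lemma~\ref{voronoi} to $\Lambda$, with $h(y)=\omega((y-x)/\Delta)e(-(\theta-a/q)y)$. As $\Delta|\theta-a/q|\gg L$, the integral transform is negligible unless $m_0^2m\asymp q^3N^2|\theta-a/q|^3$. We may thus restrict to a fixed range
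\[
u_m\coloneqq(m_0^2m/M)^{1/3}\approx1,
\]
in which the argument of $J_\pm$ is $\approx Y^3$. By Weil's bound and~\eqref{RS}, the terms $E$ contribute $\pc MQ^{1/2}Y^{-2}=Q^{3/2}$ to $\Lambda$. They contribute $\pc(KNP)^{1/2}$ to~\eqref{farey}.

In the other terms, take the absolute value inside the $y$-integral. This removes the dependence on $x$ and $\theta$. Write $y^{1/3}=x_{a/q}^{1/3}+z$, where $z\pc N^{1/3}/Y$. With $\gamma=3-3\beta$, we have
\[
\frac{3(m_0^2my)^{1/3}}{\q^{1/3}q}=u_m\big(Y\xi_q(a)+\zeta_q\big),\qquad\xi_q(a)=\Big(\frac a{A_q}\Big)^{-1/\gamma}.
\]
Here $A_q\approx A$ depends only on $q$, and $\zeta_q\pc1$ depends only on $q$ and $z$. Fix the worst choice of $z$ and of the signs. After conjugating, we may take $\varsigma=1$. Since $N=Q^2Y$, these terms contribute $\pc\mathcal S_1$, where
\[
\mathcal S_1=P^{-1/2}\sum_{m_0}m_0\sum_{q\equiv0\,(m_0)}\sum_a\Big|\sum_{u_m\approx1}\lambda'(m_0,m)S\Big(\overline{a\q},\pm m;\frac q{m_0}\Big)e\big(u_m(Y\xi_q(a)+\zeta_q)\big)\Big|
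\]
and $|\lambda'(m_0,m)|=|\lambda_{\widetilde\pi}(m_0,m)|/u_m$.

\subsection{Cauchy--Schwarz and Poisson Summation in $m$}
By~\eqref{RS},
\[
\mathcal S_1^2\pc\frac MP\sum_{m_0}m_0^2\,\mathcal T(m_0),
\]
where
\[
\mathcal T(m_0)=\sum_mw(u_m)\Big|\sum_{q\equiv0\,(m_0)}\sum_ac_q(a)S\Big(\overline{a\q},\pm m;\frac q{m_0}\Big)e\big(u_m(Y\xi_q(a)+\zeta_q)\big)\Big|^2.
\]
Here $|c_q(a)|\le1$, and $w\ge0$ is supported on $u\approx1$ and has derivatives $\pc1$. Open the square, write $q_i=m_0r_i$, and apply Poisson summation modulo $r_1r_2$. We obtain
\begin{multline*}
\mathcal T(m_0)=\frac M{m_0^2}\sum_{q_1,q_2}\sum_{k\in\Z}\sum_{d_1,d_2}\sum_{a_1,a_2}c_{q_1}(a_1)e\Big(\frac{\overline{a_1d_1\q}}{r_1}\Big)\overline{c_{q_2}(a_2)}\,e\Big(-\frac{\overline{a_2d_2\q}}{r_2}\Big)\\
\times\int w_{q_1,q_2}(u)\,e\big(Yu(\xi_{q_1}(a_1)-\xi_{q_2}(a_2))+Y\sigma u^3\big)\,du,
\end{multline*}
where $w_{q_1,q_2}(u)=3u^2w(u)e(u(\zeta_{q_1}-\zeta_{q_2}))$ and $\sigma=kQ^2/(Kq_1q_2)$. The $d_i$ are reduced residues modulo $r_i$ with $d_1r_2-d_2r_1\equiv\mp k\pmod{r_1r_2}$. The integral is negligible unless $k\pc K$.

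If $k=0$, then $q_1=q_2$ and $d_1=d_2$. Distinct values of $Y\xi_q(a)$ differ by $\succcurlyeq Y/A\ge N^\eta/K$, so only $a_1=a_2$ matters. These terms contribute $\pc MQ^2Am_0^{-4}$.

If $k\ne0$, then there are at most $(r_1,r_2)$ pairs $(d_1,d_2)$, and none unless $(r_1,r_2)\mid k$. For each pair, the sum over $a_1,a_2$ is a bilinear form whose coefficients have squared norm $\pc A$. For small $\delta$ we have $A_q\le Y^{1-\eta}$. Proposition~\ref{bilinear}, with $\rho=\eta$ and with $L$ replaced by $KL^C$, bounds the form by $O((KL)^CAY^{-\delta_0})$. These terms therefore contribute $\ll(KL)^CY^{-\delta_0}MQ^2Am_0^{-4}$.

\subsection{Endgame}
We have $M^2Q^2A/P=N^2/K$. Together with~\eqref{exceptional}, the estimates above give
\[
\mathcal S\ll NL^{-1/2}+L^C(KNP)^{1/2}+NL^CK^{-1/2}+N(KL)^CY^{-\delta_0/2},
\]
where $C$ and $\delta_0$ depend only on $\beta$ and $\eta$. Take $C_0=2C+1$, and then $\delta$ small enough. Since $P\le N^{1-\eta}$ and $Y\ge N^{1/4}$, every term is $O(NL^{-1/2})$. This proves Theorem~\ref{smooth}.\qed

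\section{Proof of Theorem~\ref{explicit}}

\subsection{Reductions}
The first bound is trivial for $\beta\ge\frac56$. For $\beta\le\frac59$, take $X=T^{3/5}$ in~\eqref{smoothing}, and apply Lemma~\ref{voronoi} with $q=1$. Only $mN\le T^\epsilon(X+P)^3$ matters. We use $y^{1/3}$ as the variable of integration.

If $mN$ exceeds a large multiple of $P^3$, the integral is $\ll N(mN)^{-2/3}$ by the first derivative test. These terms contribute $\ll T^\epsilon(X+P)$. For $\beta\ne\frac13$, the other integrals are $\ll N(mN)^{-1/3}P^{-1/2}$ by the second derivative test, and they contribute $\ll P^{3/2+\epsilon}$. For $\beta=\frac13$, there are $O(1)$ other terms, each $O(N^{2/3})$. This suffices, because $\frac{3\beta}2\le\frac12+\frac{3\beta}5$ and $\frac23\le\frac7{10}$.

Now let $\frac59<\beta<\frac56$, and take $X=T^{2\beta/5}$ in~\eqref{smoothing}. The last two terms there are $O(T^{5/6})$. It remains to prove that
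\begin{equation}\label{goal}
|\mathcal S|^2\ll\begin{cases}NP^{6/5+\epsilon}&\text{in Case I: }\beta\ne\frac23,\\ NP^{8/7+\epsilon}&\text{in Case II: }\beta=\frac23,\end{cases}
\end{equation}
when $P\asymp N^\beta$ is large and $V$ is an $X$-bump with $X\ll P^{2/5}$.

We reset the notation. Put $R=P^{1/5}$ and $K=1$ in Case I, and $R=K=P^{3/14}$ in Case II. Write
\[
u(x,y,z)=\begin{pmatrix}1&x&z\\&1&y\\&&1\end{pmatrix},\qquad
\bb(\rho_1,\rho_2;s_1,s_2,t)=\diag\Big(\frac1{\rho_2},\frac{\rho_2}{\rho_1},\rho_1\Big)\begin{pmatrix}1&&\\s_2&1&\\t&s_1&1\end{pmatrix},
\]
with $\rho_i>0$, and let $B$ be the group of matrices of the second kind. On $UB$, Haar measure is $du\,d\bb$, where $d\bb=\rho_1\rho_2\,d\rho_1\,d\rho_2\,ds_1\,ds_2\,dt$. Let $c_0$ be a small constant, fix a nonzero $\omega\ge0$ in $C_c^\infty(-c_0,c_0)$, and set
\[
f(\bb)=\omega\Big(\frac RK\log\rho_1\Big)\,\omega\Big(R\log\frac{\rho_2}{\rho_1}\Big)\,\omega(R^2s_1)\,\omega\big(R^3(s_1-s_2)\big)\,\omega\Big(\frac{R^4t}K\Big).
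\]
Then $\int f\,d\bb\asymp K^2R^{-11}$.

\subsection{The Test Vector}

\begin{lemma}\label{vector}
There is a vector $\phi$ as in Section~\ref{whittaker} such that $\|\phi\|_\infty\ll1$, $\|\phi\|_2^2\ll KR^{-5}$, and $|W_\phi-1|\le\frac12$ on the support of $f$.
\end{lemma}

\begin{proof}
Fix an even Schwartz function $k\ge0$ with $k(0)>0$ and with $\widehat k$ supported in $[-\frac14,\frac14]$. Let $\varrho$ denote right translation on $L^2(\Gamma\backslash G)$, and let $u_{ij}(x)$ be the root subgroups. Define self-adjoint operators $\xi_{ij}$ by $\varrho(u_{ij}(x))=e(x\xi_{ij})$. Put
\[
\phi_m=\widehat k(m-R\xi_{12})\,\widehat k(m-R\xi_{23})\,\widehat k(R^3\xi_{13})\phi_0,\qquad\phi=\frac1\mu\int\widehat k\Big(\frac{m-R}K\Big)\phi_m\,dm.
\]
By Fourier inversion, $\phi$ is the integral of $\overline{\psi(u)}\varrho(u)\phi_0$ over $u=u_{12}(Rx)u_{23}(Ry)u_{13}(R^3z)$, against the density
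\[
\mu^{-1}Kk(K(x+y))k(x)k(y)k(z).
\]
We choose $\mu\asymp1$ so that this is a probability density. In particular $\|\phi\|_\infty\ll1$.

\emph{The norm.} For a bounded operator $\mathsf T$, a smooth vector $v$ and $\mathsf X\in\mathfrak{sl}_3(\R)$, the fundamental theorem of calculus gives
\[
\|\mathsf Tv\|^2\ll\sum_{v'\in\{v,\mathsf Xv\}}\int_0^1\|\varrho(e^{-\tau\mathsf X})\mathsf T\varrho(e^{\tau\mathsf X})v'\|^2\,d\tau.
\]
We apply this three times to $\phi_m$, where $m\asymp R$.

First take $\mathsf X=\frac13\diag(2,-1,-1)$. It rescales $\xi_{12}$ and $\xi_{13}$ by $e^{-\tau}$ and fixes $\xi_{23}$. The operator $\xi_{13}$ commutes with the other two, and $\int_0^1|\widehat k(m-Re^{-\tau}\xi)|^2d\tau\ll R^{-1}$ uniformly in $\xi$. So we gain $R^{-1}$, and we are left with the joint spectral projection onto $|\xi_{13}|\le R^{-3}$, $|R\xi_{23}-m|\le1$. Next take $\mathsf X=E_{21}$, which fixes $\xi_{23}$ and moves $\xi_{13}$ to $\xi_{13}-\tau\xi_{23}$. As $\xi_{23}\asymp1$, this gains $R^{-3}$ and removes the condition on $\xi_{13}$. Finally, $\mathsf X=\frac13\diag(1,1,-2)$ rescales $\xi_{23}$ and gains $R^{-1}$.

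Hence $\|\phi_m\|_2^2\ll R^{-5}$. The vectors $\phi_m$ and $\phi_{m'}$ are orthogonal when $|m-m'|\ge1$, so $\|\phi\|_2^2\ll KR^{-5}$.

\emph{The Whittaker function.} Let $\bb\in\operatorname{supp}f$ have unipotent part $\bar u$. Consider $u=u(x,y,z)$ with
\[
x,y\ll R,\qquad x+y\ll R/K,\qquad z\ll R^3.
\]
We have $\bar uu=u'\bb'$, where $u'\in U$, $\bb'\in B$ and
\[
u'_{12}=\frac{x-s_1(z-xy)}{1+s_2x+(t-s_1s_2)(z-xy)},\qquad u'_{23}=\frac{y+s_2z}{1+s_1y+tz}.
\]
The last row of $\bb'$ and the first column of its inverse are those of $\bar uu$ and its inverse. This shows that $\bb'=1+O(c_0)$.

Both denominators above are $1+tz+O(c_0/R)$, and $tz\ll c_0K/R$. The numerators are $O(R)$, and their sum is $x+y+O(c_0)$. Conjugation by the diagonal part of $\bb$ multiplies each of $u_{12}'$ and $u_{23}'$ by $\rho_1^{-1}(1+O(c_0/R))$, where $\rho_1=1+O(c_0K/R)$. It follows that
\[
\overline{\psi(u)}W_{\phi_0}(\bb u)=1+O(c_0).
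\]
If the bounds on $u$ are relaxed by a factor $M\ge1$, the error becomes $O(c_0M^C)$ for an absolute $C$. This is trivial when $c_0M^C\gg1$, because $W_{\phi_0}$ is bounded. Averaging over $u$ gives $W_\phi(\bb)=1+O(c_0)$.
\end{proof}

\subsection{Unfolding}
Define $\Phi(u\bb)=\psi(u)f(\bb)$, extended by zero to $G$, and
\[
F(g)=\int e(\varphi(\nu))\frac N\nu V\Big(\frac\nu N\Big)\Phi(\ba(\nu)g)\,d\nu.
\]
By Poisson summation, $\sum_{j\in\Z}F(u_{12}(j)g)$ is the corresponding sum over integers $\nu$. Let $U_0=\{u(0,y,z)\}$. The substitution $\bb\mapsto\ba(n)^{-1}\bb$ multiplies $d\bb$ by $n^2$, so~\eqref{fourier} gives
\begin{equation}\label{unfold}
\int_{U_0(\Z)\backslash G}\phi\overline F\,dg=N\mathcal S\int_BW_\phi f\,d\bb .
\end{equation}
By integration by parts in $\nu$, the value $F(u\bb)$ is negligible unless $-u_{12}\asymp P/N$.

We now change coordinates by an element $\mathbf w\in\Gamma$ that normalises $U_0(\Z)$. Put
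\[
\mathbf w=\begin{pmatrix}0&-1&\\1&0&\\&&1\end{pmatrix},\qquad\mathbf c(x)=\begin{pmatrix}1/x&0&\\1&x&\\&&1\end{pmatrix},\qquad\text{so that}\quad\mathbf wu_{12}(x)=u_{12}(-1/x)\mathbf c(x).
\]
For $x\asymp N/P$, we find
\begin{gather*}
F(\mathbf wu(x,y,z)\bb)=e(z)\int e\Big(\varphi(\nu)-\frac\nu x\Big)\frac N\nu V\Big(\frac\nu N\Big)f(\ba(\nu)\mathbf c(x)\bb)\,d\nu,\\
\ba(\nu)\mathbf c(x)\bb=\bb\Big(\nu^{-1/3}\rho_1,\ \nu^{-2/3}x\rho_2;\ s_1,\ s_2+\frac{\rho_1}{x\rho_2^2},\ t\Big).
\end{gather*}
On the support, the shift in $s_2$ is $O(1/P)$, which is smaller than $R^{-3}$. Define $\nu_x$ by $\varphi'(\nu_x)=1/x$. By Lemma~\ref{stat}, the integral is, up to a negligible error,
\[
\mathsf F_\bb(x)=NP^{-1/2}e(\theta(x))\Omega_\bb(x),\qquad\theta(x)=\varphi(\nu_x)-\frac{\nu_x}x,\qquad\Omega_\bb^{(j)}\ll\Big(\frac{P^{7/5}}N\Big)^j.
\]

Where $\Omega_\bb(x)\ne0$, we have
\[
\nu_x^{1/3}=\rho_1(1+O(K/R)),\qquad\rho_2/\rho_1=\nu_x^{1/3}\varphi'(\nu_x)(1+O(1/R)).
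\]
In Case II, the function $\nu^{1/3}\varphi'(\nu)$ is constant. In both cases, therefore, $\bb$ lies in a set $\mathcal B$ defined by
\[
\rho_1\asymp N^{1/3},\quad\rho_2=\rho_1^2\varphi'(\rho_1^3)(1+O(R^{-1})),\quad s_1\ll R^{-2},\quad s_1-s_2\ll R^{-3},\quad t\ll KR^{-4}.
\]
Its measure is $\asymp KP^2R^{-10}$. Moreover $\Omega_\bb$ is supported in an interval of length $O(H)$, where $H=KN/(PR)\gg1$. In Case I it has total variation $O(1)$. Indeed, with $X_1=\max(X,R)$, its derivative is $O(PX_1/N)$ and its support has length $O(N/(PX_1))$.

Summing over $u_{12}(\Z)$ produces a function $\mathcal Z$ on $U(\Z)\backslash G$, supported in $U\mathcal B$:
\[
\mathcal Z(u(x,y,z)\bb)=e(z)\sum_{c\in\Z}\mathsf F_\bb(x+c)e(cy).
\]
Up to a negligible error, the left-hand side of~\eqref{unfold} is the inner product of $\phi$ with $\sum_{\gamma\in U(\Z)\backslash\Gamma}\mathcal Z(\gamma g)$. The number of nonzero terms in this series is at most
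\[
\mathcal N(g)=\#\{\gamma\in U(\Z)\backslash\SL_3(\Z):\gamma g\in U\mathcal B\}.
\]
Apply Cauchy--Schwarz to the inner product and then to the series, and unfold. Lemma~\ref{vector} gives
\begin{equation}\label{CS}
N^2K^4R^{-22}|\mathcal S|^2\ll KR^{-5}\int_{\mathcal B}\mathcal I(\bb)\,d\bb+N^{-100},\qquad\mathcal I(\bb)=\int_{U(\Z)\backslash U}|\mathcal Z(u\bb)|^2\mathcal N(u\bb)\,du.
\end{equation}

\subsection{Fourier Coefficients of $|\mathcal Z|^2$}
Fix $\bb\in\mathcal B$, and write $\mathsf F=\mathsf F_\bb$. The function $Z(x,y)=|\mathcal Z(u(x,y,0)\bb)|^2$ on $\R^2/\Z^2$ has Fourier coefficients
\[
\widehat Z(j,h)=\int\mathsf F(x+h)\overline{\mathsf F(x)}e(-jx)\,dx,
\]
which vanish unless $h\ll H$. Put
\[
\m=\frac{HN^2}P,\qquad A=\frac{PK}{R^4},\qquad\ell_1=\frac{\rho_1^2}{\rho_2R^2}\asymp\frac N{PR^2},\qquad\ell_2=\frac{\rho_2^2}{\rho_1R^2}\asymp\frac{P^2}{NR^2}.
\]
These parameters satisfy the following relations.
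\begin{itemize}
\item In Case I, $A=R\asymp\ell_1\ell_2$, $H\asymp R\ell_1$ and $R^{-1}\ll\ell_i\ll R^2$.
\item In Case II, $\ell_1\asymp\ell_2\asymp\ell\coloneqq P^{1/14}$, $R=\ell^3$ and $A=\ell^5$.
\end{itemize}

\begin{lemma}\label{zak}
We have $\int_0^1Z\,dy\ll\m$ for every $x$, and $\int_0^1Z\,dx\ll\m$ for every $y$. In Case I,
\[
\sum_{jh\ne0}|jh|^\epsilon|\widehat Z(j,h)|\ll\m RP^{O(\epsilon)}.
\]
In Case II, $\widehat Z(j,h)\ll\m$, and $\widehat Z(j,h)$ is negligible unless $|j-\theta''h|\le1$. Here $\theta''\asymp1$ is a constant.
\end{lemma}

\begin{proof}
We have
\[
\theta'(x)=\frac{\nu_x}{x^2}=\frac{P^2}N\Big(\frac{Px}N\Big)^{\frac{2\beta-1}{1-\beta}}.
\]
Thus $|\theta''|\asymp\ell_2/\ell_1$. In Case I, $|\theta'''|\asymp R^2/H^3$, and in Case II, $\theta''$ is constant.

The two marginals are $\sum_c|\mathsf F(x+c)|^2$ and $\sum_j|\widehat{\mathsf F}(j-y)|^2$. The first is $O(\m)$. By Lemma~\ref{stat}, $\widehat{\mathsf F}\ll NP^{-1/2}|\theta''|^{-1/2}$, and $\widehat{\mathsf F}$ is negligible outside an interval of length $O(H|\theta''|)$. Since $H|\theta''|\gg1$, the second marginal is also $O(\m)$.

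In Case II, the phase in $\widehat Z(j,h)$ is linear with slope $\theta''h-j$, and $\Omega_\bb$ varies on the scale $P^{1/10}$. This gives the last assertion.

In Case I, fix $x_0$ in the support of $\mathsf F$. On that support, $\theta'(x+h)-\theta'(x)=h\theta''(x_0)+O(\ell_2)$. The amplitude varies on the scale $\ell_1$, and $\ell_1\ell_2\asymp R$. So $\widehat Z(j,h)$ is negligible unless $j=h\theta''(x_0)+O(\ell_2)$. The second derivative test gives
\[
\widehat Z(j,h)\ll\frac{N^2}P|h\theta'''|^{-1/2}\ll\frac\m R\Big(\frac H{|h|}\Big)^{1/2}.
\]
If $\ell_2\gg1$, there are $O(\ell_2)$ values of $j$ for each $h$, and the sum of these bounds is $\ll\m\ell_2H/R\ll\m R$. If $\ell_2$ is small, each $j\ne0$ allows $O(\ell_1)$ values of $h$, all of size $|j|\ell_1/\ell_2$. Here $j\ll R\ell_2$, and the sum is again $\ll\m\ell_1\ell_2\ll\m R$.
\end{proof}

\subsection{Counting Flags}

\begin{lemma}\label{count}
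We have $\mathcal I(\bb)\ll\m P^\epsilon$ in Case I, and $\mathcal I(\bb)\ll\m P^{1/14+\epsilon}$ in Case II.
\end{lemma}

\begin{proof}
A coset $U(\Z)\gamma$ is determined by the last row $(a_1,b_1,c_1)$ of $\gamma$ and the first column $(c_2,b_2,a_2)^t$ of $\gamma^{-1}$. Both vectors are primitive, and $a_1c_2+b_1b_2+a_2c_1=0$. For $u=u(x,y,z)$, the corresponding vectors for $\gamma u$ are $(a_1,B_1,C_1)$ and $(C_2,B_2,a_2)^t$, where
\[
B_1=b_1+a_1x,\quad C_1=c_1+b_1y+a_1z,\quad B_2=b_2-a_2y,\quad C_2=c_2-B_2x-a_2z.
\]
They satisfy $a_1C_2+B_1B_2+a_2C_1=0$.

Suppose that $\gamma u\bb\in U\bb'$ with $\bb'\in\mathcal B$. Multiply on the right by the inverse of the unipotent part of $\bb$. Comparing last rows, and first columns of inverses, gives $a_i\ll A$ and
\[
C_i=\rho_i'/\rho_i,\qquad B_1=\ell_1C_1R^2(s_1'-s_1),\qquad B_2=-\ell_2C_2R^2(s_2'-s_2).
\]
With $\kappa=3\beta-1>0$, we conclude that
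\begin{equation}\label{conditions}
a_i\ll A,\quad B_i\ll\ell_i,\quad C_i\asymp1,\quad C_2=C_1^\kappa+O\Big(\frac1R\Big),\quad\frac{B_1}{\ell_1C_1}+\frac{B_2}{\ell_2C_2}\ll\frac1R.
\end{equation}
We must integrate the number of solutions against $Z(x,y)$ over $[0,1]^3$.

\emph{Terms with $a_1=a_2=0$.} Here $b_1b_2=0$. If $b_1=0$, then $c_1=1$, $b_2\ll\ell_2/R$ and $c_2-b_2x=1+O(1/R)$. These conditions involve only $x$. For $b_2\ne0$, the sum over $c_2$ of the measure of the admissible $x$ is $O(1/R)$. By Lemma~\ref{zak}, the contribution is $\ll\m(1+\ell_2/R^2)\ll\m$. The case $b_2=0$ is symmetric.

\emph{Terms with exactly one $a_i=0$.} Suppose that $a_1=0$; the other case is symmetric. By primitivity, $b_1\ne0$ and $(a_2,b_2)=l(b_1,-c_1)$ for an integer $l\ne0$. Thus $B_2=-lC_1$, so $b_1\ll\ell_1$ and $l\ll\ell_2$. Summing over $c_2$ and integrating over $z$ gives $O(1/R)$. The remaining condition $c_1+b_1y\asymp1$ does not involve $x$. Integrating over $x$ and $y$, and summing over $c_1$, gives $O(\m)$. The contribution is $\ll\m\ell_1\ell_2/R\ll\m$.

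\emph{Terms with $a_1a_2\ne0$.} Put $C=C_1$, $\sigma_1=B_1/(\ell_1C)$ and $\sigma_2=-B_2/(\ell_2C^\kappa)$. Then~\eqref{conditions} implies
\begin{equation}\label{generic}
C\asymp1,\quad\sigma_1\ll1,\quad\sigma_1-\sigma_2\ll\frac1R,\quad\ell_1\ell_2\sigma_1\sigma_2=\frac{a_1}C+\frac{a_2}{C^\kappa}+O\Big(\frac{|a_1|}R\Big).
\end{equation}
Let $\mathcal G(B_1,B_2,C)$ be a majorant of the indicator function of this set, and let $d=(a_1,a_2)$. We must have $d\mid b_1b_2$. Then $c_1$ runs through one class modulo $a_1/d$, and determines $c_2$. The sum over $c_1$ and the integral over $z$ combine to give $\frac d{|a_1|}\int dC$.

Next write $d=d_1d_2$ with $d_i\mid b_i$, put $p_i=|a_i|/d_i$, and unfold the sums over $b_1$ and $b_2$. The pair $(a_1,a_2)$ contributes at most
\begin{equation}\label{pair}
\sum_{d_1d_2=d}\frac1{|a_1|}\iiint\mathcal G(B_1,B_2,C)\sum_{p_1\mid j,\ p_2\mid h}\widehat Z(j,h)\,e\Big(\frac{jB_1}{a_1}-\frac{hB_2}{a_2}\Big)\,dB_1\,dB_2\,dC.
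\end{equation}
The terms with $j=0$, and those with $h=0$, are averages of the marginals of $Z$. Their total in the inner sum is therefore $O(\m)$. A given pair $(j,h)$ with $jh\ne0$ occurs for $O(|jh|^\epsilon)$ quadruples $(a_1,a_2,d_1,d_2)$, because $d_2\mid p_1\mid j$ and $d_1\mid p_2\mid h$. Write $v(a_1,a_2)=|a_1|^{-1}\iiint\mathcal G$, and note that $dB_1\,dB_2\asymp\ell_1\ell_2\,d\sigma_1\,d\sigma_2$.

In Case I, let $\mathcal G$ be the indicator function itself. Given $a_1\ll R$ and $(C,\sigma_1,\sigma_2)$, there are $O(1)$ values of $a_2$. Hence $\sum_{a_2}v(a_1,a_2)\ll1/|a_1|$, and the terms with $jh=0$ contribute $O(\m P^\epsilon)$. For fixed $a_1,a_2,C$, the conditions~\eqref{generic} confine $(\sigma_1+\sigma_2)^2$ to an interval of length $O(|a_1|/R^2)$. Hence
\[
v(a_1,a_2)\ll\frac R{|a_1|}\cdot\frac1R\cdot\frac{|a_1|^{1/2}}R\ll\frac1R.
\]
By Lemma~\ref{zak}, the terms with $jh\ne0$ also contribute $O(\m P^\epsilon)$.

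In Case II, the argument is symmetric in the two indices, so we may assume that $|a_2|\le|a_1|$. Here $\kappa=1$ and $\ell^2<R$. We take for $\mathcal G$ the indicator function of
\[
C\asymp1,\qquad\sigma_1\ll1,\qquad\ell_1\ell_2C\sigma_1^2=a_1+a_2+O(1+|a_1|/R),
\]
multiplied by $k_1(R(\sigma_1-\sigma_2))$. Here $k_1\ge0$ is a fixed Schwartz function that is at least $1$ on a large interval and has compactly supported Fourier transform. The terms with $jh=0$ contribute
\[
\ll\m P^\epsilon\sum_{0<|a_1|\ll A}\frac{\ell^2}{R|a_1|}\Big(1+\frac{|a_1|}R\Big)\ll\m\ell P^\epsilon.
\]
For the other terms, the $B_2$-integral in~\eqref{pair} vanishes unless $h\ll|a_2|R/\ell$. In that range $v(a_1,a_2)\ll\ell^2/(R|a_1|)\ll\ell/|h|$. By Lemma~\ref{zak}, only $O(1)$ values of $j$ matter for each $h$. These terms also contribute $O(\m\ell P^\epsilon)$.
\end{proof}

\subsection{Endgame}
The product of $\m$ and the measure of $\mathcal B$ is $\asymp N^3K^2R^{-11}$. Insert Lemma~\ref{count} into~\eqref{CS}. In Case I we obtain $|\mathcal S|^2\ll NR^6P^\epsilon=NP^{6/5+\epsilon}$. In Case II we obtain $|\mathcal S|^2\ll NR^5P^{1/14+\epsilon}=NP^{8/7+\epsilon}$. This is~\eqref{goal}. Since $\frac12+\frac23\cdot\frac47=\frac{37}{42}$, Theorem~\ref{explicit} follows.\qed

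\appendix

\section{The Bilinear Estimate}

\begin{proposition}\label{bilinear}
Fix $\gamma,\rho>0$. There exists $\delta_0>0$ with the following property. Let $Y,L\ge2$, $0<A_1,A_2\le Y^{1-\rho}$ and $L^{-1}\le|\sigma|\le L$. Let $w$ be smooth and supported in $[-L,L]$, with all derivatives $\pc1$. For $i=1,2$, let $c_i$ be a sequence supported on positive integers $a$ for which $\xi_i(a)\coloneqq(a/A_i)^{-1/\gamma}$ lies in $[L^{-1},L]$. Then
\[
\sum_{a_1,a_2}c_1(a_1)\overline{c_2(a_2)}\int w(u)\,e\big(Yu(\xi_1(a_1)-\xi_2(a_2))+Y\sigma u^3\big)\,du\pc Y^{-\delta_0}\|c_1\|_2\|c_2\|_2.
\]
\end{proposition}

\subsection{Approximate Invariance}
Normalise $\|c_i\|_2=1$. Fix an integer $n\ge\max(10,1/\rho)$, and put $J=Y^{1/(3n)}$ and $J_1=\lfloor J^{1/2}\rfloor$. Multiplying $a$ and $A_i$ by the same positive integer, we may assume that $Y/(2J)<A_i\le Y/J$. Choose real smooth functions as follows, all with support and derivatives $\pc1$:
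\begin{itemize}
\item $F(\xi)=\xi^{-\gamma}$ on $[1/(4L),4L]$, and $\Theta(u)=\sigma u^3$ on $[-3L,3L]$;
\item $\chi=1$ on $[1/L,L]$, with support in $[1/(2L),2L]$;
\item $w_0=1$ on $[-L,L]$, with support in $[-2L,2L]$.
\end{itemize}
The sum to be bounded is $\langle v_1,v_2\rangle$, where
\[
v_1=w(u)\sum_ac_1(a)e(Yu\xi_1(a)),\qquad v_2=e(-Y\Theta(u))w_0(u)\sum_ac_2(a)e(Yu\xi_2(a)).
\]
In the notation of Section~\ref{calculus}, define
\[
F_1=F(D),\qquad F_2=F(D+\Theta'),\qquad U_i=e(A_iF_i),\qquad E=\chi(D+\Theta')\chi(D)w_0.
\]
The $U_i$ are unitary, and $F_1,F_2,E\in\mathcal C$.

We have $\widehat v_1(\tau)=\sum_ac_1(a)\widehat w(\tau-Y\xi_1(a))$, and the points $Y\xi_1(a)$ are separated by $\succcurlyeq1$. Hence $\|v_1\|\pc1$. If a function $G$ vanishes at all the relevant $\xi_1(a)$, then $|G(\tau/Y)|\le\|G'\|_\infty|\tau-Y\xi_1(a)|/Y$ for each of them. Hence $\|G(D)v_1\|\pc\|G'\|_\infty/Y$. The same bounds hold for $e(Y\Theta)v_2$. In particular the proposition is trivial for bounded $Y$, so we assume that $J$ is large.

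Since $A_iF(\xi_i(a))=a$ is an integer, we may take $G=e(jA_iF)-1$. We may also take $G=1-\chi$. These choices give
\[
\|U_i^jv_i-v_i\|\pc|j|/J,\qquad\langle v_1,v_2\rangle=\langle v,v_2\rangle+\mathcal O(Y^{-1}),\qquad\text{where }v=Ev_1.
\]
Also $\|[U_1^j,E]\|\le2\pi|j|A_1\|[F_1,E]\|\pc|j|/J$, so $\|U_1^jv-v\|\pc|j|/J$.

Replace $v_2$ by $\E_{l\le J_1}U_2^{-l}v_2$ and use Cauchy--Schwarz. Then replace $v$ by $U_1^jv$ and average over $j\le J_1$. We obtain
\begin{equation}\label{reduce}
|\langle v_1,v_2\rangle|^2\pc J^{-1/2}+\max_{1\le l\le J_1}|\langle U_2^lv,v\rangle|\pc J^{-1/2}+\max_{1\le l\le J_1}\big\|\E_{j\le J_1}U_1^{-j}U_2^lU_1^jE\big\|.
\end{equation}

\subsection{Nonvanishing of Iterated Commutators}
Define $B_0=F_2$ and $B_{s+1}=-2\pi iY[F_1,B_s]$. Then $B_s\in\mathcal C$ has principal symbol
\[
b_s=(-F'(\xi))^s\,\partial_u^sF(\xi+\Theta'(u)).
\]
The principal symbol of $E$ is $b_E=\chi(\xi+\Theta'(u))\chi(\xi)w_0(u)$. Near its support, $F(\xi+\Theta'(u))$ equals $p=\mathsf q^{-\gamma}$, where $\mathsf q=\xi+3\sigma u^2\approx1$. Differentiate the identity $\mathsf qp'+\gamma\mathsf q'p=0$ in $u$. For $s\ge1$, this gives
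\[
\mathsf q\,p^{(s+1)}+(s+\gamma)\mathsf q'p^{(s)}+3\sigma s(s-1+2\gamma)\,p^{(s-1)}=0.
\]
The last coefficient is $\succcurlyeq1$ in absolute value. Descending induction yields $1\pc p\pc|p^{(s)}|+|p^{(s+1)}|$. Thus $b_s^2+b_{s+1}^2\succcurlyeq1$ on the support of $b_E$, for every fixed $s$.

Take $s=4n$, and quantise the symbols $b_Eb_{s'}/(b_s^2+b_{s+1}^2)$ for $s'=s,s+1$. We obtain
\begin{equation}\label{elliptic}
E=B_{4n}\,\mathcal O(1)+B_{4n+1}\,\mathcal O(1)+\mathcal O(Y^{-1}).
\end{equation}

\subsection{Differencing}
Below, a \emph{polynomial} is a polynomial in $t$ of bounded degree with coefficients in $\mathcal C$. A continuously differentiable family of unitary operators $W(t)$, $t\in\R$, has \emph{type $(s,\Lambda)$} if $W'(t)=2\pi i\Lambda W(t)H(t)$, where $H$ has the following expansion. For each fixed $r$ there is a polynomial $G_r$ such that
\begin{equation}\label{type}
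H(t)=\sum_{0\le k<r}\frac{t^k}{k!}B_{s+k}+J^{-1/2}G_r(t)+\mathcal O(J^{-r/2})\qquad(t\ll J^{-1/2}).
\end{equation}

\begin{lemma}\label{difference}
\textup{(i)} For $1\le l\le J_1$, the family $W(t)=e(-tYF_1)U_2^le(tYF_1)$ has type $(1,lA_2)$.

\textup{(ii)} Suppose that $W$ has type $(s,\Lambda)$, where $0<\Lambda\le YJ^{-1/2}$, and that $1/(2J)\le h\le J^{-1/2}$. Then $W_h(t)=W(t)^*W(t+h)$ has type $(s+1,h\Lambda)$.
\end{lemma}

\begin{proof}
(i) Put $\tau=lA_2/Y\le J^{-1/2}$. Differentiation gives
\[
H(t)=\tau^{-1}e(-tYF_1)\big(F_1-e(-\tau YF_2)F_1e(\tau YF_2)\big)e(tYF_1).
\]
Apply Taylor's formula, first in $\tau$ and then in $t$. Each derivative is a commutator with $-2\pi iYF_i$, an operation that preserves $\mathcal C$. The remainders are controlled because conjugation by a unitary operator preserves norms. The bracket is $\tau B_1$ plus terms of higher order in $\tau$, and~\eqref{type} follows.

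(ii) The operator $H(t)$ is self-adjoint. Hence $W_h'=2\pi ih\Lambda W_hH_h$, where
\[
H_h(t)=h^{-1}\big(H(t+h)-W_h(t)^*H(t)W_h(t)\big).
\]
Let $\widetilde H$ be the polynomial part of~\eqref{type} with $r+2$ in place of $r$. Replacing $H$ by $\widetilde H$ changes $H_h$ by $\mathcal O(J^{-r/2})$. The quotient $h^{-1}(\widetilde H(t+h)-\widetilde H(t))$ is $\widetilde H'(t)$ plus $h$ times a polynomial. It therefore has the form~\eqref{type} with $s+1$ in place of $s$.

It remains to treat the conjugation. For $B\in\mathcal C$, we have
\[
W(t)BW(t)^*=W(t+h)BW(t+h)^*-\int_t^{t+h}W(\tau)[2\pi i\Lambda H(\tau),B]W(\tau)^*\,d\tau.
\]
In the integral, replace $H(\tau)$ by a polynomial approximation~\eqref{type} of much higher order. The error is admissible because $\Lambda\le J^{3n}$. The commutator then lies in $(\Lambda/Y)\mathcal C$, so we can apply the same identity to it, with $\tau$ in place of $t$. Iterate $r+2$ times. The $k$-fold integral over a simplex is $(h\Lambda/Y)^k$ times a polynomial, conjugated by $W(t+h)$. Taking $B=\widetilde H(t)$, we find that
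\[
h^{-1}\big(W_h(t)^*\widetilde H(t)W_h(t)-\widetilde H(t)\big)
\]
is $\Lambda/Y$ times a polynomial, up to $\mathcal O(J^{-r/2})$. Since $\Lambda/Y\le J^{-1/2}$, this can be absorbed into $G_r$.
\end{proof}

\subsection{Proof of Proposition~\ref{bilinear}}
Fix $s\in\{4n,4n+1\}$, and put $\theta=A_1/Y\in(1/(2J),1/J]$. For a family $W$ of unitary operators, write
\[
\mathcal M(W)=\big\|\E_{j\le J_1}W(j\theta)B_s\big\|.
\]
The family in Lemma~\ref{difference}(i) satisfies $W(j\theta)=U_1^{-j}U_2^lU_1^j$. By~\eqref{reduce} and~\eqref{elliptic}, it suffices to show that $\mathcal M(W)\pc J^{-c}$ for this family, with some $c=c(n)>0$.

Write $lA_2=J^\lambda$, so that $3n-\frac54\le\lambda\le3n-\frac12$. Define $\vartheta$ and $\nu$ by
\[
(s-1)(1-\vartheta)=\lambda-\tfrac34,\qquad\nu=\frac1{40n}.
\]
As $n\ge10$, we have $\frac18\le\vartheta\le\frac38$.

For any family $W$ and unit vector $x$, apply van der Corput's inequality to the vectors $W(j\theta)B_sx$, with shifts $1\le k\le J^\vartheta$. Explicitly, we shift $j$ by $k$, average over $k$, and use Cauchy--Schwarz in $j$. Each shift of the range of $j$ costs $\mathcal O(J^{\vartheta-1/2})$. The pairs of shifts with $|k-k'|\le J^{\vartheta-\nu}$ have proportion $O(J^{-\nu})$. Every other pair gives an average of $\langle W_h(j\theta)B_sx,B_sx\rangle$, or its conjugate, with $h=|k-k'|\theta$. Hence
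\begin{equation}\label{vdC}
\mathcal M(W)^2\pc J^{-\nu}+\max_{\frac12J^{\vartheta-\nu-1}\le h\le J^{\vartheta-1}}\mathcal M(W_h).
\end{equation}

Apply~\eqref{vdC} $s-1$ times. By Lemma~\ref{difference}, we arrive at families $W^\sharp$ of type $(s,\Lambda)$, where
\[
J^{3/4-(s-1)\nu}\ll\Lambda\le J^{3/4}.
\]
In particular $\Lambda\ge J^{5/8}$. For such a family, \eqref{type} gives $H(t)=B_s+\mathcal O(J^{-1/2})$, and therefore
\[
W^\sharp((j+1)\theta)-W^\sharp(j\theta)=2\pi i\Lambda\theta\big(W^\sharp(j\theta)B_s+\mathcal O(J^{-1/2}+\Lambda\theta)\big).
\]
The left-hand side telescopes when summed over $j\le J_1$. Consequently
\[
\mathcal M(W^\sharp)\pc(\Lambda\theta J_1)^{-1}+J^{-1/2}+\Lambda\theta\ll J^{-1/8}.
\]
Returning through~\eqref{vdC} gives $\mathcal M(W)\pc J^{-\nu/2^s}$. Only boundedly many expansions and derivatives have been used, so the total loss is a fixed power of $L$. This proves the proposition.\qed

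\begin{thebibliography}{JPSS81}

\bibitem[Agg21]{Agg} K. Aggarwal, \emph{A new subconvex bound for $\mathrm{GL}(3)$ $L$-functions in the $t$-aspect}, Int. J. Number Theory \textbf{17} (2021), 1111--1138.

\bibitem[ALM22]{ALM} K. Aggarwal, W. H. Leung, and R. Munshi, \emph{Short second moment bound and subconvexity for $\mathrm{GL}(3)$ $L$-functions}, arXiv:2206.06517.

\bibitem[Ber87]{Ber} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem[BFG88]{BFG} D. Bump, S. Friedberg, and D. Goldfeld, \emph{Poincar\'e series and Kloosterman sums for $\mathrm{SL}(3,\mathbb Z)$}, Acta Arith. \textbf{50} (1988), 31--89.

\bibitem[BI86]{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986), 449--472.

\bibitem[Blo12]{Blo} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $\mathrm{GL}(3)$}, Amer. J. Math. \textbf{134} (2012), 1385--1421.

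\bibitem[CN62]{CN} K. Chandrasekharan and R. Narasimhan, \emph{Functional equations with multiple gamma factors and the average order of arithmetical functions}, Ann. of Math. \textbf{76} (1962), 93--136.

\bibitem[DLY24]{DLY} A. Dasgupta, W. H. Leung, and M. P. Young, \emph{The second moment of the $\mathrm{GL}_3$ standard $L$-function on the critical line}, arXiv:2407.06962.

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[Hua23]{Hua} B. Huang, \emph{On the Rankin--Selberg problem, II}, arXiv:2307.11479.

\bibitem[IT13]{IT} A. Ichino and N. Templier, \emph{On the Vorono\u{\i} formula for $\mathrm{GL}(n)$}, Amer. J. Math. \textbf{135} (2013), 65--101.

\bibitem[JLW21]{JLW} Y. Jiang, G. L\"u, and Z. Wang, \emph{Exponential sums with multiplicative coefficients without the Ramanujan conjecture}, Math. Ann. \textbf{379} (2021), 589--632.

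\bibitem[JPSS81]{JPSS} H. Jacquet, I. Piatetski-Shapiro, and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.

\bibitem[Jut87]{Jut} M. Jutila, \emph{Lectures on a Method in the Theory of Exponential Sums}, Tata Institute Lectures 80, Springer, 1987.

\bibitem[KL23]{KL} I. Kaneko and W. H. Leung, \emph{Non-linear additive twists of $\mathrm{GL}_3$ Hecke eigenvalues}, arXiv:2311.13788.

\bibitem[KMS22]{KMS} S. Kumar, K. Mallesham, and S. K. Singh, \emph{Non-linear additive twists of $GL(3)\times GL(2)$ and $GL(3)$ Maass forms}, Monatsh. Math. \textbf{199} (2022), 315--361.

\bibitem[Mat13]{Mat} N. Matringe, \emph{Essential Whittaker functions for $\mathrm{GL}(n)$}, Doc. Math. \textbf{18} (2013), 1191--1214.

\bibitem[Mil06]{Mil} S. D. Miller, \emph{Cancellation in additively twisted sums on $\mathrm{GL}(n)$}, Amer. J. Math. \textbf{128} (2006), 699--729.

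\bibitem[MS06]{MS} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $\mathrm{GL}(3)$}, Ann. of Math. \textbf{164} (2006), 423--488.

\bibitem[Mun15]{Mun} R. Munshi, \emph{The circle method and bounds for $L$-functions, III}, J. Amer. Math. Soc. \textbf{28} (2015), 913--938.

\bibitem[Nel21]{Nel} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[NV21]{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

\bibitem[Qi20]{Qi} Z. Qi, \emph{Theory of fundamental Bessel functions of high rank}, Mem. Amer. Math. Soc. \textbf{267} (2020), no.~1303.

\bibitem[RY15]{RY} X. Ren and Y. Ye, \emph{Resonance of automorphic forms for $GL(3)$}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2137--2157.

\bibitem[Ven10]{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

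\bibitem[Zho18]{Zho} F. Zhou, \emph{The Voronoi formula on $\mathrm{GL}(3)$ with ramification}, arXiv:1806.10786.

\bibitem[Zwo12]{Zwo} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
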